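\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bS}{\mathbf{S}}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[Proposition]{Remark}

\begin{document}

\title[Verma modules and the auxiliary field problem.]
{Complexes of Verma modules over supertranslation algebras and the auxiliary field problem.}
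\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A self-dual complex of Verma modules is used to write eleven-dimensional supergravity, to all orders around flat space, with finitely many fields and $17$ off-shell supersymmetries. No finite set of auxiliary fields gives more than $17$, or more than $9$ in the case of maximal super Yang--Mills theory.
\end{abstract}
\maketitle

\section{Introduction.}

In \cite{KR} Kac and Rudakov built complexes of generalized Verma modules over $E(3,8)$ and $E(5,10)$ out of one operator $\nabla$, a sum of odd generators multiplied by commuting elements of a Weyl algebra. Different Fock modules give different complexes, which can then be joined by morphisms of higher order. Here we carry this construction over to supertranslation algebras and apply it to the auxiliary field problem.

The $16$ supersymmetries of maximal super Yang--Mills theory and the $32$ supersymmetries of eleven-dimensional supergravity \cite{CJS} satisfy their commutation relations only modulo the field equations. The problem is to remove this defect, for as many of them as possible, by adding finitely many auxiliary fields.

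Siegel and Ro\v{c}ek \cite{SR} and Rivelles and Taylor \cite{RT} gave counting arguments against a complete solution. These concern the whole algebra and make assumptions on the Lorentz representations and the pairing of the auxiliary fields, and the problem has continued to be regarded as open \cite{GLPR}. In the positive direction, Berkovits \cite{B1} closed $9$ supersymmetries of Yang--Mills theory with seven auxiliary scalars (see also \cite{Ev}, \cite{BBBM}). For eleven-dimensional supergravity the pure spinor action \cite{C} has all $32$, but with infinitely many fields. With finitely many fields and a local action, the largest number known to us is $4$ \cite{BBBL}.

We show that the maximum is exactly $9$ for Yang--Mills theory and exactly $17$ for supergravity (Theorem~\ref{th:final}). The formulation with $17$ supersymmetries is obtained by joining one half of a complex of Verma modules to its dual (Figure~1). The upper bounds come from the jump of a signature across the light cone, and need no assumption on the spins or dimensions of the auxiliary fields.

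Our supergravity action is a formal power series around flat space. We have not found it in closed form, and we do not know the smallest possible set of auxiliary fields.

\section{Morphisms between complexes of Verma modules.}

Let $V$ and $\Sigma$ be finite-dimensional real vector spaces and let $\gamma:\Sigma\to V$ be a quadratic map. The \emph{supertranslation algebra} has central even part $V$ and odd part $\{Q_\epsilon\,|\,\epsilon\in\Sigma\}$, with $Q_\epsilon^2=\gamma(\epsilon)$. Let $U$ be its enveloping algebra and $R\subset U$ the symmetric algebra of $V$. We choose a basis $Q_a$ of the odd part, with dual even coordinates $\lambda^a$, and put
\[
Q(\lambda)=\sum_a\lambda^aQ_a ,\qquad\hbox{so that}\quad Q(\lambda)^2=\gamma(\lambda).
\]
By a \emph{Verma module} we mean a free $U$-module of finite rank.

All modules carry a parity, which alone governs signs. A complex has in addition a $\ZZ$-grading by \emph{degree}. Its differential is odd and of degree $1$, and in a complex of $U$-modules it anticommutes with the $Q_a$. The sign $\simeq$ means ``homotopic''. We give $\lambda^a$ degree $1$.

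Let $(E,\delta)$ be a bounded complex of free $R$-modules of finite rank. A \emph{homotopy action} on $E$ is an odd element of total degree $1$
\begin{equation}\label{eq:D}
D=\delta+\sum_a\lambda^aQ_a^E+D_2+D_3+\dots\in\End_R(E)[\lambda]
\quad\hbox{with}\quad D^2=\gamma(\lambda),
\end{equation}
where $D_k$ has order $k$ in $\lambda$. Let $\lambda^a$ act as $\partial/\partial\theta_a$ on the Fock module $\RR[\theta]$, where the $\theta_a$ are even and of degree $-1$. Then
\[
M=U\otimes_RE[\theta]
\]
is bounded above and is a Verma module in each degree. Define
\begin{equation}\label{eq:nabla}
\nabla(u\otimes y)=(-1)^{|u|}\Big(u\otimes Dy-\sum_auQ_a\otimes\lambda^ay\Big),
\end{equation}
and let $\iota:E\to M$ be the map $x\mapsto1\otimes x$.

\begin{Proposition}\label{prop:M}
(a) $\nabla^2=0$.

(b) The map $\iota$ is a homotopy equivalence over $R$. There is an $R$-linear chain map $r:M\to E$ with $r\iota=1$. One has $Q_a\iota\simeq\iota Q_a^E$.

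(c) Let $(N,\delta)$ be a complex of $U$-modules, and let $\Phi\in\Hom_R(E,N)[[\lambda]]$ be even, of total degree $0$, with
\begin{equation}\label{eq:Phi}
(\delta+Q(\lambda))\,\Phi=\Phi D .
\end{equation}
Then $\varphi(u\otimes y)=u\,(\Phi y)|_{\theta=0}$ is a morphism of complexes of $U$-modules $M\to N$, and $\varphi\iota=\Phi|_{\lambda=0}$.
\end{Proposition}

\begin{proof}
The mixed terms in $\nabla^2(1\otimes y)$ cancel, and what remains is $1\otimes(D^2-\gamma(\lambda))y=0$. This is (a).

Filter $M$ by the number of $Q$'s plus the number of $\theta$'s. The associated graded complex is the tensor product of $(E,\delta)$ and the polynomial de Rham complex $\Lambda(\Sigma)\otimes\RR[\theta]$. Hence $M/\iota E$ is acyclic. It is bounded above and $R$-free, so it is contractible and splits off from $M$. For $x\in E$ we have
\[
\nabla(1\otimes x\theta_a)=1\otimes(\delta x)\theta_a+1\otimes Q_a^Ex-Q_a\otimes x ,
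\]
which gives the homotopy in (b).

Finally, (\ref{eq:Phi}) says that $\delta\varphi=\varphi\nabla$ on the generators $1\otimes y$, and (c) follows.
\end{proof}

\begin{remark}
The second term of (\ref{eq:nabla}) is the operator $\nabla_A$ of \cite{KR}, and (c) is modelled on their description of morphisms by one element $\Phi$. In \cite{KR} the Fock module is cut down by the quadrics $\gamma(\lambda)$, as it is in the pure spinor formalism \cite{B2}, \cite{EHS}. Here the quadrics are cancelled by $D^2$, as in the resolutions of Shamash and Eisenbud \cite{Ei}.
\end{remark}

Let $N$ be a complex of $R$-modules or $U$-modules which is free of finite rank over $R$ in each degree. Its dual $N^\dagger$ has the terms
\[
(N^\dagger)^i=\Hom_R(N^{-1-i},R),
\]
with reversed parity and with the contragredient action of $\delta$, $V$ and $Q_a$. We identify $N^{\dagger\dagger}$ with $N$, choosing the sign so that the antibracket of \S3 is a map $\omega$ with $\omega^\dagger=\omega$. The dual of a Verma module is a Verma module, generated by the functionals that extract the coefficient of $\prod_aQ_a$. In particular $M^\dagger$ is a complex of Verma modules. It is built on the opposite Fock module, where $\lambda^a$ acts by multiplication.

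The next proposition joins a quotient of $M$ to its dual. It is a form of algebraic surgery \cite{R}.

\begin{Proposition}\label{prop:join}
Let $0\to L\to M\overset{\pi}{\to}T\to0$ be an exact sequence of complexes of Verma modules. Let $\varphi=\varphi^\dagger:M\to M^\dagger$ be a morphism such that $\varphi|_L=\pi^\dagger\psi$ for some $\psi:L\to T^\dagger$. Put
\[
\hE=(M\oplus T^\dagger)/\{(l,-\psi l)\,|\,l\in L\},
\]
and let $j:M\to\hE$ be the natural map.

(a) There is an exact sequence $0\to T^\dagger\to\hE\to T\to0$, and an isomorphism of complexes of $U$-modules $\widehat\omega=\widehat\omega^\dagger:\hE\to\hE^\dagger$ with $j^\dagger\widehat\omega j=\varphi$.

(b) If $\psi$ is a homotopy equivalence over $R$, then so is $j$.
\end{Proposition}

\begin{proof}
The sequence is the push-out of the given one along $\psi$. The self-adjoint morphism
\[
M\oplus T^\dagger\to M^\dagger\oplus T,\qquad (y,t)\mapsto(\varphi y+\pi^\dagger t,\ \pi y)
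\]
kills the elements $(l,-\psi l)$, so it descends to a morphism $\widehat\omega$. Both $\hE$ and $\hE^\dagger$ are extensions of $T$ by $T^\dagger$, and $\widehat\omega$ induces the identity on both ends. This proves (a).

The map $j$ is a map of termwise split extensions, equal to $\psi$ on the subcomplex and to the identity on the quotient. This proves (b).
\end{proof}

\section{Auxiliary fields and eleven-dimensional supergravity.}

From now on $V$ is Minkowski space of dimension $d\ge2$, so that $R=\RR[\partial_0,\dots,\partial_{d-1}]$, and $\Sigma$ is a subspace of the real space of supercharges. As usual, $\gamma(\epsilon)$ is a non-zero causal vector for $\epsilon\neq0$.

An \emph{action} is a translation invariant local functional of finitely many real bosonic and fermionic fields. It is a formal power series in the fields, and begins with quadratic terms. An \emph{auxiliary extension} of an action $S_0(\phi)$ is an action obtained from
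\begin{equation}\label{eq:aux}
S_0(\phi)+\tfrac12\int F\cdot GF
\end{equation}
by an invertible, local, translation invariant, formal change of the fields $\phi,F,\sigma$ that fixes zero. Here $G$ is a parity preserving matrix invertible over $R$. The fields $F$ are the auxiliary fields. The fields $\sigma$ do not occur in (\ref{eq:aux}); they are the ones removed in a Wess--Zumino gauge. Both sets are finite.

We say that $\Sigma$ is \emph{realized off shell} if the action has odd local translation invariant symmetries $Q_\epsilon$, linear in $\epsilon\in\Sigma$ and vanishing at zero fields, with the following property. Without use of the field equations, $Q_\epsilon^2-\gamma(\epsilon)$ is a gauge transformation whose parameter is a local function vanishing at zero fields. Thus we do not allow off-shell central charges such as those of \cite{SSW}.

Now let $d=11$. We use two gradings besides the degree. The \emph{dimension} is $1$ for $\partial_\mu$ and $\frac12$ for a supercharge. The \emph{weight} is the dimension plus the eigenvalue of a fixed boost generator, which has eigenvalues $0,\pm1$ on vectors and $\pm\frac12$ on spinors. There are $16$ independent supercharges $Q_1,\dots,Q_{16}$ of weight $0$. Let $Q_0$ be any non-zero supercharge of weight $1$, and let $\Sigma_{17}$ be the span of $Q_0,\dots,Q_{16}$. In a light-cone basis of $V$ the weights are
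\begin{equation}\label{eq:weights}
\partial_+,\,Q_1,\dots,Q_{16}:\ 0;\qquad
\partial_1,\dots,\partial_9,\,Q_0:\ 1;\qquad
\partial_-=Q_0^2:\ 2 .
\end{equation}

\begin{Theorem}\label{th:17}
The action of eleven-dimensional supergravity, expanded around flat space, has an auxiliary extension with the following properties.

(a) Its fields are the components of finitely many unconstrained superfields on $\RR^{11|17}$. So $\Sigma_{17}$ acts on them linearly, and $Q_\epsilon^2=\gamma(\epsilon)$ holds identically.

(b) In every order the action is an integral over $\RR^{11|17}$.

(c) The $17$ symmetries agree with the usual supersymmetries up to gauge transformations and terms vanishing on shell.
\end{Theorem}

The proof occupies \S\S4--5. We first recall the antifield formalism \cite{BV}.

A \emph{BV complex} is a complex $(E,\delta)$ of $R$-modules, free of finite rank in each degree, with an isomorphism $\omega=\omega^\dagger:E\to E^\dagger$. It need not be bounded. Its basis consists of fields in degree $0$, ghosts in positive degrees and antifields in negative degrees. All our complexes are graded by dimension and weight, and all maps are homogeneous. The dual of a basis vector of dimension $\Delta$ and weight $w$ gets dimension $2-\Delta$ and weight $2-w$. The variable $\theta_a$ has the dimension and weight of $Q_a$, and $\lambda^a$ has the opposite ones.

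For complexes $N_1,\dots,N_m$ put
\[
X(N_1,\dots,N_m)=(N_1\otimes_\RR\dots\otimes_\RR N_m)/(\hbox{total derivatives}).
\]
In each total degree, dimension and weight we take the direct \emph{product} over the degrees of the factors. The space $\fg_m(E)$ of local functionals of order $m$ is the symmetric part of $X(E,\dots,E)$, with $m$ factors.

Contraction of one pair of factors by $\omega$ gives the antibracket $\fg_m\times\fg_{m'}\to\fg_{m+m'-2}$. It raises the degree by $1$ and lowers dimension and weight by $2$. It involves no infinite sums, since the degree of a contracted factor is determined by the degrees of the other factors. The map $q\mapsto\{q,\cdot\}$ identifies $\fg_2(E)$ with the complex of $\omega$-skew operators, which is a direct summand of $\End_R(E)$. We call $q$ the Hamiltonian of its operator.

From now on $E$ is the BV complex of linearized eleven-dimensional supergravity. The fields are the fluctuation of the vielbein and the $3$-form, both of dimension $0$, and the gravitino, of dimension $\frac12$. In degree $1$ there are ghosts for diffeomorphisms, local Lorentz transformations and local supersymmetry. The $3$-form has ghosts in degrees $1,2,3$. So $E$ lies in degrees $-4,\dots,3$. The generators of half-integral dimension are exactly the spinorial ones, and hence \emph{all weights are integers}. We shall use three standard facts.

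\smallskip
(B1) Let $E(p)$ be obtained by substituting $p\in\CC^{11}$ for $\partial$. If $p\ne0$, it has cohomology only in degrees $-1$ and $0$. If $p^2\neq0$, it is exact.

\smallskip
Indeed, for $p\neq0$ the symbols of the gauge transformations of the vielbein and the gravitino are injective, and the ghosts of the $3$-form give a Koszul complex. For $p^2\ne0$ every plane wave solution is pure gauge. The negative degrees follow by duality.

\smallskip
(B2) There is an even Lorentz invariant $S\in\prod_{m\geq2}\fg_m(E)$ of degree $0$, dimension $2$ and weight $2$, with $\{S,S\}=0$. Its quadratic part is the Hamiltonian of $\delta$. Its part without ghosts and antifields is the action $S_0$ of \cite{CJS}, and the terms linear in the antifields of degree $-1$ give the gauge transformations.

\smallskip
This is the existence of a local solution of the master equation \cite{FH}, \cite{H}. Every term of $S_0$ has dimension $2$, and $S$ is found by solving linear equations one after another, so it can be chosen homogeneous and invariant.

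Let $H_a$ be the derivative of $S$ along the constant shift of the supersymmetry ghost corresponding to $Q_a$. Differentiating $\{S,S\}=0$ we get $\{S,H_a\}=0$. The functional $H_a$ is even and of degree $-1$. It has no linear term, because the quadratic part of $S$ contains only derivatives of this ghost. Its quadratic part is therefore the Hamiltonian of an odd $\omega$-skew chain map $Q_a^E$, which extends the linearized supersymmetry transformation. The on-shell closure of the algebra \cite{CJS} gives the last fact.

\smallskip
(B3) On the module $H^0(E)$ of gauge invariant linear expressions modulo field equations, $(\sum_a\lambda^aQ_a^E)^2=\gamma(\lambda)$.

\section{A self-dual complex of Verma modules.}

In this section and the next, $\Sigma=\Sigma_{17}$. The following lemma removes the obstructions that we shall meet in constructing homotopies.

\begin{Lemma}\label{lem:van}
(a) The complex $\End_R(E)$ has no cohomology in negative degrees. A chain map $E\to E$ of degree $0$ that vanishes on $H^0(E)$ is homotopic to zero.

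(b) For $m\ge3$ the complex $(\fg_m(E),\delta)$ has no cohomology in negative degrees.
\end{Lemma}

\begin{proof}
We may extend scalars to $\CC$. We use the following form of the acyclicity lemma \cite{PS}. Let $Y$ be a bounded complex of free modules of finite rank over a polynomial ring. For a prime $\fp$, let $\ell(\fp)$ be the lowest degree in which the fibre of $Y$ at $\fp$ has cohomology ($+\infty$ if there is none). Then
\begin{equation}\label{eq:AL}
\hgt\fp+\ell(\fp)\geq0\ \hbox{ for all }\fp\qquad\hbox{implies}\qquad H^{<0}(Y)=0 .
\end{equation}
To see this, let $H^i(Y)$ be the lowest non-zero cohomology and let $\fp$ be minimal in its support. Then the local cohomology of $Y_\fp$ at $\fp$ is non-zero in degree $i$. But $Y_\fp$ is equivalent to a free complex in degrees $\ge\ell(\fp)$, and a free module has local cohomology only in degree $\hgt\fp$. So $i\geq\hgt\fp+\ell(\fp)$.

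By (B1) and (\ref{eq:AL}), $H^{<0}(E)=0$. By (B1), the modules $H^k(E)$, $k=1,2,3$, have finite length. In the derived category we have the exact sequence
\[
\Hom(\tau_{>0}E,E[i])\to\Hom(E,E[i])\to\Hom(H^0(E),E[i]).
\]
The first term is built from the groups $\Ext_R^{i+k-l}(H^k(E),E^l)$ with $1\le k\le3$ and $l\geq-4$. For $i\le0$ they vanish, since $i+k-l\le7<11$. The last term is zero for $i<0$ and equals $\End_R(H^0(E))$ for $i=0$. This proves (a).

The complex $Y=X(E,\dots,E)$ is free over the ring of polynomials in $m$ momenta with $p_1+\dots+p_m=0$, and its fibres are $\bigotimes_i E(p_i)$. By (B1) we need to consider only primes at which all $p_i^2$ vanish. Suppose that $t$ of the momenta vanish at $\fp$ and $u=m-t$ do not. Then $u\neq1$ and $\ell(\fp)\geq-4t-u$.

If $u=0$, then $\hgt\fp=11(m-1)$. If $u=2$, then $t\geq1$ and $\hgt\fp\geq11t+1$. If $u\geq3$, then $\hgt\fp\ge11t+u$, because the product of $u-1$ light cones is irreducible and the square of the sum of the momenta is not identically zero on it. In all cases (\ref{eq:AL}) applies. Since $\fg_m(E)$ is a direct summand of $Y$, we get (b).
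\end{proof}

We first complete $\delta+\sum\lambda^aQ_a^E$ to a homotopy action. Suppose that $D^2-\gamma(\lambda)$ begins in order $k\geq2$ in $\lambda$. It commutes with $D$, so its leading coefficients are cocycles of degree $2-k$ in $\End_R(E)$. They are coboundaries by Lemma~\ref{lem:van}(a), where for $k=2$ we use (B3). So they can be cancelled by a choice of $D_k$. The process stops because $E$ is bounded. Proposition~\ref{prop:M} now gives a complex of Verma modules $(M,\nabla)$.

Next we lift $\omega$ to a morphism $M\to M^\dagger$, by solving (\ref{eq:Phi}) with $N=M^\dagger$ and $\Phi|_{\lambda=0}=r^\dagger\omega$. For any $\Phi$ the error $\mathcal E=(\delta+Q(\lambda))\Phi-\Phi D$ satisfies
\[
(\delta+Q(\lambda))\mathcal E+\mathcal ED=0 .
\]
If $\mathcal E$ begins in order $k\geq1$, its leading coefficients are therefore cocycles of degree $1-k$ in $\Hom_R(E,M^\dagger)$. This complex is homotopy equivalent to $\End_R(E)$, so for $k\geq2$ they are coboundaries. For $k=1$ we need $Q_ar^\dagger\omega\simeq r^\dagger\omega Q_a^E$. This follows by dualizing $rQ_a\simeq Q_a^Er$ and using that $Q_a^E$ is $\omega$-skew.

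So $\Phi$ exists, and the corresponding morphism $\varphi$ satisfies $\iota^\dagger\varphi\iota=\omega$. After replacing it by $\frac12(\varphi+\varphi^\dagger)$ we have
\begin{equation}\label{eq:phi}
\varphi=\varphi^\dagger,\qquad \iota^\dagger\varphi\iota=\omega .
\end{equation}
In particular $\varphi$ is a quasi-isomorphism.

Up to here the choice of $\Sigma$ has played no role. Now consider the subalgebra
\[
R'=R[Q_0]=\RR[\partial_+,\partial_1,\dots,\partial_9,Q_0]\subset U .
\]
It is a polynomial ring, positively graded by dimension. By (\ref{eq:weights}), $U$ is a free $R'$-module with a basis of weight $0$, namely the ordered monomials in $Q_1,\dots,Q_{16}$. The complex $M$ is bounded above and has bounded cohomology. By Hilbert's syzygy theorem it is homotopy equivalent over $R'$ to a \emph{bounded} complex $P$ of free $R'$-modules of finite rank. Then $M^\dagger$ is homotopy equivalent to $P^\dagger$, which is of the same kind. It follows that $\varphi$ is a homotopy equivalence over $R'$.

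For a free graded $R'$-module $N$, let $N_{\le0}$ be the submodule generated by the elements of weight $\leq0$. All weights of $R'$ are non-negative, so $N_{\le0}$ is spanned over $R'$ by the basis vectors of weight $\le0$. Thus $N\mapsto N_{\leq0}$ and $N\mapsto N/N_{\leq0}$ are additive functors with free values, and they preserve homotopy equivalences. Put
\[
L=M_{\le0},\qquad T=M/L .
\]
These are complexes of Verma modules, generated in weights $\le0$ and $\geq1$ respectively.

A free $R'$-module with one generator $e$ of weight $w$ has the $R$-basis $e,Q_0e$. The dual basis has weights $2-w$ and $1-w$, so the dual module is generated in weight $1-w$. \emph{The reflection $w\mapsto1-w$ interchanges the integers $\le0$ and the integers $\geq1$.} Hence
\[
(M^\dagger)_{\le0}=\pi^\dagger T^\dagger .
\]
Therefore $\varphi$ restricts to a morphism $\psi:L\to T^\dagger$, which is a homotopy equivalence over $R'$. Proposition~\ref{prop:join} now produces the complex $\hE$ shown in Figure~1. By (\ref{eq:phi}) the homotopy equivalence $j\iota:E\to\hE$ preserves the pairings, so its image is an orthogonal direct summand. We have obtained parts (a)--(c) of the next proposition.

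\begin{figure}[htbp]
\[
\begin{array}{ccccccccccccc}
\cdots&\to&T^{-5}&\to&T^{-4}&\to&\cdots&\to&T^{3}&&&&\\
&&&\searrow&&\searrow&&\searrow&&\searrow&&&\\
&&&&(T^\dagger)^{-4}&\to&\cdots&\to&(T^\dagger)^{3}&\to&(T^\dagger)^{4}&\to&\cdots
\end{array}
\]
\caption{}
\end{figure}

\begin{Proposition}\label{prop:free}
(a) $\hE$ is a BV complex of Verma modules with a $U$-linear pairing. It is an extension of $T$ by $T^\dagger$.

(b) $T^\dagger$ is bounded below. $T$ is generated in weights $\geq1$, and is homotopy equivalent over $R'$ to a bounded free complex generated in weights $\geq1$.

(c) Over $R$ there is an orthogonal decomposition $\hE=E\oplus E^\perp$ with $E^\perp$ contractible, and $Q_a\simeq Q_a^E\oplus0$.

(d) Let $S^\perp$ be the Hamiltonian of the differential of $E^\perp$. In a suitable basis $F,\sigma$ of $(E^\perp)^0$, the part of $S^\perp$ without ghosts and antifields is $\frac12\int F\cdot GF$, with $G$ a constant invertible matrix.
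\end{Proposition}

\begin{proof}
It remains to prove (d). The matrix of this quadratic functional is that of $\delta:(E^\perp)^{-1}\to(E^\perp)^0$. The image of $\delta$ is a direct summand, because $E^\perp$ is contractible. Choose homogeneous bases $F$ of the image and $\sigma$ of a complement. By self-adjointness only the $(F,F)$ block $G$ of the matrix is non-zero. This block is surjective, hence invertible over $R$.

Write $G=G_0(1+\nu)$, where $G_0$ is the constant term. The matrix $\nu$ is homogeneous and has no constant term, so it is nilpotent. It is self-adjoint with respect to $G_0$, so the substitution $F\mapsto(1+\nu)^{-1/2}F$ turns $G$ into $G_0$.
\end{proof}

Although $\hE$ may be infinite in both directions, $\hE^0$ is a free $U$-module of finite rank. Its generators are the superfields of Theorem~\ref{th:17}.

\section{The interaction terms.}

Write $\fg_m=\fg_m(\hE)$ and $\fh=\prod_{m\ge3}\fg_m$. Translations act trivially on functionals, so $U$ acts on them through the exterior algebra $\Lambda=\Lambda(\Sigma)$. For a complex $X$ of $\Lambda$-modules, $\bd=\delta+Q(\lambda)$ is a differential on $X[[\lambda]]$. The elements of $X$ killed by all $Q_a$ form a subcomplex $X^Q$, and we put
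\[
\mathcal K(X)=X[[\lambda]]/X^Q .
\]

\begin{Lemma}\label{lem:K}
For $m\geq3$ the complex $\mathcal K(\fg_m)$ is acyclic in weight $2$.
\end{Lemma}

\begin{proof}
The complex $\fg_m$ is a direct summand of $X(\hE,\dots,\hE)$. By Proposition~\ref{prop:free}(a) the latter has a finite filtration, termwise split over $\Lambda$, with quotients $X=X(N_1,\dots,N_m)$, where each $N_i$ is $T$ or $T^\dagger$. It suffices to treat these quotients.

Suppose first that some factor, say $N_1$, is $T^\dagger$. Filter $\mathcal K(X)$ by the subcomplexes in which this factor has degree $\geq i$. The filtration begins at $i=-4$, and it is complete because we use direct products. So we may replace $N_1$ by the single module $U$.

For any complex $Z$ of $U$-modules, the map $u\otimes z\mapsto u\cdot(1\otimes z)$ is a bijection of $U\otimes Z$. It carries the action on the first factor to the diagonal action. Dividing by total derivatives we get
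\begin{equation}\label{eq:tensor}
X(U,N_2,\dots,N_m)\cong\Lambda\otimes Z,\qquad Z=N_2\otimes\dots\otimes N_m ,
\end{equation}
where the $Q_a$ act only on $\Lambda$ and $\delta$ acts only on $Z$. The Koszul complex $\Lambda[\lambda]/\Lambda^Q$ has a contraction that lowers the order in $\lambda$ by one. It induces a contraction of $\mathcal K(\Lambda\otimes Z)$.

Suppose now that all factors are $T$. Then $X$ has weights $\geq m\ge3$, so in weight $2$ we have $\mathcal K(X)=X[[\lambda]]$. Filter this complex by the order in $\lambda^1,\dots,\lambda^{16}$. The filtration is complete, and these variables have weight $0$. So it suffices to show that $(X[[\lambda^0]],\delta+\lambda^0Q_0)$ is acyclic in weight $2$.

Up to homotopy this complex depends only on the homotopy type of $T$ over $R'$. We may therefore replace $T$ by the bounded complex of Proposition~\ref{prop:free}(b). Then $X$ is bounded, and it is free over $\RR[Q_0]/(Q_0^2)$ by the analogue of (\ref{eq:tensor}) for $R'$. Hence $X[[\lambda^0]]$ is quasi-isomorphic to the kernel of $Q_0$ in $X$, which has weights $\geq3$.
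\end{proof}

Put $\hS=S+S^\perp$, so that $\{\hS,\hS\}=0$, and let $q_a\in\fg_2$ be the Hamiltonian of $Q_a$. By Proposition~\ref{prop:free}(c), $q_a$ is the sum of the quadratic part of $H_a$ and a coboundary $\delta b_a$, with $b_a\in\fg_2$. Thus
\begin{equation}\label{eq:H}
\widehat H_a=H_a+\{\hS,b_a\}
\end{equation}
has quadratic part $q_a$ and satisfies $\{\hS,\widehat H_a\}=0$.

We consider even functionals of total degree $0$, dimension $2$ and weight $2$, of the form
\[
\bS=\hS^{(2)}+\sum_a\lambda^aq_a+I,\qquad I\in\fh[[\lambda]],
\]
where $\hS^{(2)}$ is the quadratic part of $\hS$. We impose on them the extended master equation (compare \cite{BHW})
\begin{equation}\label{eq:MC}
\bd I+\tfrac12\{I,I\}=0 .
\end{equation}
It says that $\frac12\{\bS,\bS\}$ is the Hamiltonian of the translation $\gamma(\lambda)$. This Hamiltonian is central. Hence (\ref{eq:MC}) is preserved by the canonical transformations
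\begin{equation}\label{eq:can}
\bS\mapsto e^{\ad J}\bS ,
\end{equation}
where $J\in\fh[[\lambda]]$ is odd, of degree $-1$, dimension $2$ and weight $2$.

\begin{Proposition}\label{prop:int}
(a) Equation (\ref{eq:MC}) has a solution with $\bS=\hS+\sum_a\lambda^a\widehat H_a+O(\lambda^2)$.

(b) A convergent product of transformations (\ref{eq:can}) carries it to a solution with $I\in\fh^Q$.
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:free}(c), $\fg_m$ is homotopy equivalent to $\fg_m(E)$. Lemma~\ref{lem:van}(b), applied to one value of $m$ after another, shows that $(\fh,\{\hS,\cdot\})$ has no cohomology in negative degrees.

The prescribed terms solve (\ref{eq:MC}) modulo $O(\lambda^2)$. The left side $\mathcal E$ of (\ref{eq:MC}) always satisfies $\bd\mathcal E+\{I,\mathcal E\}=0$. If it begins in order $k\geq2$ in $\lambda$, its leading coefficients are cocycles of $(\fh,\{\hS,\cdot\})$ of degree $1-k<0$. They can therefore be cancelled by changing $I$ in order $k$. This proves (a).

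Let $I^{(m)}\in\fg_m[[\lambda]]$ be the components of $I$, and suppose that $I^{(l)}\in\fg_l^Q$ for $3\le l<m$. The bracket of invariant functionals is invariant, so (\ref{eq:MC}) gives $\bd I^{(m)}\in\fg_m^Q$. By Lemma~\ref{lem:K} there is $J\in\fg_m[[\lambda]]$ with $I^{(m)}-\bd J\in\fg_m^Q$. The transformation (\ref{eq:can}) subtracts $\bd J$ from $I^{(m)}$ and does not change the lower components. Induction on $m$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:17}]
Put $\lambda=0$ in Proposition~\ref{prop:int}(b). We find that a product of canonical transformations $e^{\ad J}$, with $J\in\fg_3,\fg_4,\dots$, carries $\hS$ to a functional $S'$ killed by all $Q_a$.

For a functional $W$ of degree $0$, let $W|$ be its part without ghosts and antifields. Counting degrees, we see that $\{J,W\}|=v_J(W|)$. Here $v_J$ is the local vector field given by the terms of $J$ that have one factor of degree $-1$ and all other factors of degree $0$. Hence $S'|$ is obtained from $\hS|$ by a formal local change of fields. By (B2) and Proposition~\ref{prop:free}(d), $\hS|$ has the form (\ref{eq:aux}). So $S'|$ is an auxiliary extension of $S_0$. Its fields form an $R$-basis of the Verma module $\hE^0$, which proves (a).

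The $Q_a$ preserve the degree of each factor, so they kill $S'|$. By (\ref{eq:tensor}), the functionals of order $m$ in the fields form a direct summand of a free $\Lambda$-module. An invariant one is therefore $Q_0Q_1\cdots Q_{16}$ applied to a local functional, that is, a superspace integral. This is (b).

Finally, compare the terms linear in $\lambda$ in Proposition~\ref{prop:int}. Together with (\ref{eq:H}) they show that the preimage of $q_a$ under our canonical transformation is $H_a+\{\hS,b'_a\}$, for some $b'_a$ of degree $-2$. The vector field of $\{\hS,b'_a\}$ is a gauge transformation plus terms proportional to the field equations. This is (c).
\end{proof}

\section{The number of off-shell supersymmetries.}

We return to arbitrary $d\geq2$ and $\Sigma$, and put $s=\dim\Sigma$. Let $a(s)$ be the smallest dimension of a non-zero real vector space with $s-1$ anticommuting complex structures. The dimension of every such space is divisible by $a(s)$, and by \cite{ABS}
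\[
a(1),\dots,a(8)=1,2,4,4,8,8,8,8,\qquad a(s+8)=16\,a(s).
\]
These numbers are known to divide the number of components of an off-shell multiplet \cite{GR}. That number can be changed at will by adding auxiliary fields. We shall use signatures instead.

Write the quadratic part of an action as $\frac12\int(\phi\cdot K_0\phi+\chi\cdot K_1\chi)$, where $\phi$ are now the bosons and $\chi$ the fermions. Let $t$ denote transposition combined with $\partial\mapsto-\partial$. Then $K_0^t=K_0$ and $K_1^t=-K_1$. For a real covector $p$, the substitution $\partial=ip$ turns $t$ into Hermitian conjugation, so $K_0(ip)$ is a Hermitian matrix.

\begin{Lemma}\label{lem:sign}
If $\Sigma$ is realized off shell, then the signature of $K_0(ip)$ is divisible by $a(s)$ for all real $p$ outside a proper algebraic subset.
\end{Lemma}

\begin{proof}
Let $\phi\mapsto A_\epsilon\chi$, $\chi\mapsto B_\epsilon\phi$ be the linear part of $Q_\epsilon$. Invariance of the quadratic action means that
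\begin{equation}\label{eq:inv}
K_0A_\epsilon=-B_\epsilon^tK_1,\qquad K_1B_\epsilon=A_\epsilon^tK_0 .
\end{equation}
Linearized gauge transformations are killed by $K_0$ and $K_1$, so off-shell closure gives
\begin{equation}\label{eq:clos}
K_0(A_\epsilon B_\epsilon-\gamma(\epsilon))=0,\qquad K_1(B_\epsilon A_\epsilon-\gamma(\epsilon))=0 .
\end{equation}

The quadratic form $\gamma_p(\epsilon)=\langle p,\gamma(\epsilon)\rangle$ on $\Sigma$ is definite for timelike $p$. So for $p$ outside a proper algebraic subset it is non-degenerate, and the matrices $K_0(p)$ and $K_0(ip)$ have the same rank $\rho$. Fix such a $p$, and choose an orthogonal basis $\epsilon_1,\dots,\epsilon_s$ with $\gamma_p(\epsilon_b)=\eta_b=\pm1$.

Substitute $\partial=zp$, working over $\RR$ if $z=1$ and over $\CC$ if $z=i$. Let $W_0$ and $W_1$ be the quotients of the spaces of bosons and fermions by the kernels of $K_0$ and $K_1$. By (\ref{eq:inv}), $A_\epsilon$ and $B_\epsilon$ induce an odd operator on $W_0\oplus W_1$. By (\ref{eq:clos}), its square is $z\gamma_p(\epsilon)$. Hence the operators
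\[
J_b=z^{-1}A_{\epsilon_b}B_{\epsilon_s},\qquad b=1,\dots,s-1,
\]
on $W_0$ anticommute and satisfy $J_b^2=-\eta_b\eta_s$.

Let $z=i$, and let $h$ be the non-degenerate Hermitian form on $W_0$ given by $K_0(ip)$. By (\ref{eq:inv}) and (\ref{eq:clos}),
\[
(K_0A_{\epsilon_b}B_{\epsilon_s})^*=B_{\epsilon_s}^*K_1B_{\epsilon_b}
=-K_0A_{\epsilon_s}B_{\epsilon_b}=K_0A_{\epsilon_b}B_{\epsilon_s}.
\]
So $J_b$ is skew with respect to $h$, and
\[
h(J_bx,J_bx)=\eta_b\eta_s\,h(x,x).
\]
If $\gamma_p$ is indefinite, some $J_b$ reverses the sign of $h$, and the signature is $0$.

If $\gamma_p$ is definite, the $J_b$ are anticommuting complex structures. They generate a finite group preserving $h$, so they preserve a maximal negative subspace, of complex dimension $\rho_-$, say. Viewing it as a real space we get $a(s)\,|\,2\rho_-$. Taking $z=1$ we get $a(s)\,|\,\rho$. The signature is $\rho-2\rho_-$, which completes the proof.
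\end{proof}

We say that an action has \emph{$n$ bosonic polarizations} if the signature of $K_0(ip)$ takes one value for all timelike $p$, one value for all spacelike $p$, and the first exceeds the second by $2n$. This property is preserved by dimensional reduction to any $d\geq2$.

For the standard massless fields $n$ is the usual number. Indeed, let $p^2\neq0$, with $p^2>0$ for timelike $p$. Modulo gauge the fields are tensors on $p^\perp$, whose metric has signature $(d-1,0)$ for timelike $p$ and $(d-2,1)$ for spacelike $p$. For a $k$-form the Hermitian form is $p^2|\phi|^2$, and the two signatures are
\[
\tbinom{d-1}{k}\quad\hbox{and}\quad\tbinom{d-2}{k-1}-\tbinom{d-2}{k},
\qquad\hbox{so that}\quad n=\tbinom{d-2}{k}.
\]
For the graviton, with $d\geq3$, it is $p^2(|\phi|^2-|\mathrm{tr}\,\phi|^2)$, and the signatures are
\[
\tbinom d2-2\quad\hbox{and}\quad 2(d-2)+2-\tbinom d2,
\qquad\hbox{so that}\quad n=\tfrac12d(d-3).
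\]
Thus $n=8$ for the ten-dimensional vector multiplet, and $n=44+84=128$ for eleven-dimensional supergravity.

Passing to an auxiliary extension adds to the signature that of the bosonic block of $G(ip)$. This block is invertible for all real $p$, so its signature does not depend on $p$. Hence $n$ does not change. Applying Lemma~\ref{lem:sign} to one generic timelike and one generic spacelike $p$, we obtain the following.

\begin{Proposition}\label{prop:bound}
Suppose that an action has $n$ bosonic polarizations, and that $s$ independent supercharges are realized off shell in one of its auxiliary extensions. Then $a(s)$ divides $2n$.
\end{Proposition}

\begin{remark}
For the ten-dimensional vector field the two signatures are $9$ and $-7$. The seven scalars of \cite{B1} change them to $16=a(9)$ and $0$, in agreement with Lemma~\ref{lem:sign}.

Half-maximal supergravity in dimension $d$ with $k$ vector multiplets has $n=8(d-2+k)$. So all $16$ supercharges can be off shell only if $d+k\equiv2\pmod 8$. The linearized theory of \cite{HNV} is the case $d=10$, $k=0$.
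\end{remark}

We can now state the solution of the problem. In the Yang--Mills case we require, as is customary, that the constant gauge transformations act linearly on all fields, and that $G$, the change of fields and the $Q_\epsilon$ be equivariant.

\begin{Theorem}\label{th:final}
The largest number of independent supercharges that can be realized off shell with finitely many auxiliary fields is

(a) $9$, for maximal super Yang--Mills theory in any dimension $2\leq d\leq10$, with gauge group $U(1)$ or any non-abelian compact connected group;

(b) $17$, for eleven-dimensional supergravity and for its dimensional reductions to $2\le d\le10$, expanded around flat space.
\end{Theorem}

\begin{proof}
For one vector multiplet $2n=16$, while $a(10)=32$. So $s\leq9$ by Proposition~\ref{prop:bound}, whose proof uses only the quadratic action and the relations (\ref{eq:inv}), (\ref{eq:clos}). A non-abelian gauge algebra $\mathfrak k$ has a simple ideal $\mathfrak k_1$. It is an absolutely irreducible $\mathfrak k$-module with a positive invariant form, and it occurs once in $\mathfrak k$. Applying $\Hom_{\mathfrak k}(\mathfrak k_1,\cdot)$ to the fields and to all the matrices, we are reduced to one vector multiplet. The value $9$ is attained by the action of \cite{B1} and its reductions. This proves (a).

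For supergravity $2n=256$, while $a(18)=512$. So $s\leq17$. The value $17$ is attained by the action of Theorem~\ref{th:17} and its reductions.
\end{proof}

\end{document}
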